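\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\negl}{\mathrm{negl}}

\begin{document}

\title{Two-level Schwarz Preconditioners with Coarse Spaces below the $k^{d-1}$ Barrier for Helmholtz Problems in Rough Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a homogeneous medium, the local solution space of the Helmholtz equation with wavenumber $k$ has effective dimension of order $k^{d-1}$. We prove that in almost every sufficiently rough medium this dimension is much smaller. Let $d\in\{2,3\}$, and add to an arbitrary bounded squared refractive index a $k$-independent random field of H\"older exponent $\alpha\in[0,\frac12)$, with isotropic and layered components. Then, with high probability, the multiscale spectral generalized finite element method (MS-GFEM) reaches any polynomial accuracy on a subdomain of size $H$ with $k^{2\alpha}(kH)^{d-2}$ local basis functions, up to logarithmic factors.

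As a consequence, a two-level restricted additive Schwarz preconditioner with fixed subdomains and a coarse space of dimension $k^{d-2+2\alpha}(\log k)^{O(1)}$ makes GMRES converge at a rate of $k^{-1}$. For $d=2$ and $\alpha=0$ the coarse space has polylogarithmic dimension. No stability or nontrapping assumption is made, the diffusion tensor is only bounded and measurable, and the mesh only has to satisfy $kh\le1$. In particular, the result holds for a prevalent set of coefficients in $L^\infty$ and in $C^\alpha$. The key step is a form of Ohm's law for the numerical rank of the Green's operator across a random slab.
\end{abstract}

\noindent{\bf MSC Classes:} {\tt 65N55, 65N30, 65F10, 35J05, 35R60}

\section{Introduction}

Discretizations of the Helmholtz equation at wavenumber $k$ lead to indefinite linear systems with at least of order $k^d$ unknowns. Two-level domain decomposition methods split the solution of these systems into independent local solves and one coarse solve, which carries the waves over long distances. The coarse problem couples all subdomains, so its size limits the frequencies that can be treated in parallel. It is therefore a basic question how small the coarse space can be, especially in the strongly heterogeneous media of seismic imaging.

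A wavenumber-explicit convergence theory is now available for several two-level methods, with spectral coarse spaces \cite{HuLi,MASZ,Hk} and with piecewise-polynomial ones \cite{GalkSpence,GrahamSpence,GST}. Our starting point is the restricted additive Schwarz (RAS) preconditioner of Ma, Alber, Scheichl, and Zhang \cite{MASZ}. Its coarse space is that of the Multiscale Spectral Generalized Finite Element Method (MS-GFEM) \cite{BL,MAS}, and its convergence rate is governed by the eigenvalues of local problems on Helmholtz-harmonic spaces. For coercive problems these eigenvalues are now known to decay like $\exp(-cn^{1/(d-1)})$; see \cite{HMP} and the references there. At high frequency, the main issue is how many eigenvalues precede the onset of the decay.

The theory in \cite{MASZ} assumes a polynomial stability bound and subdomains of size $H\lesssim k^{-1}$. The coarse space then has dimension at least of order $k^d$, as does a piecewise-polynomial coarse space that resolves the wavelength. The two-dimensional constant-coefficient experiments in \cite{MASZ} indicate that, for fixed $H$, of order $k=k^{d-1}$ functions are needed. This is the number of propagating directions, and it agrees with the lower bounds of Engquist and Zhao \cite{EZ} on the separation rank of the free-space Green's function. It is natural to regard $k^{d-1}$ as a barrier, and heterogeneity as an additional difficulty.

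In this paper, we show that typical rough heterogeneity removes this barrier. The medium is an arbitrary bounded background plus a random multiscale field of H\"older exponent $\alpha<\frac12$. It is fixed, and does not change with $k$. Up to logarithmic factors, we prove the following with high probability.
\begin{itemize}
\item The Green's operator across a slab of thickness $\delta$ and cross-section of diameter $H$ has numerical rank at most $k^{2\alpha}(kH)^{d-1}/(k\delta)$ (Theorem~\ref{thm:slab}).
\item MS-GFEM needs at most $k^{2\alpha}(kH)^{d-2}$ functions per subdomain (Corollary~\ref{cor:local}).
\item With a minimal-residual coarse solve, the two-level RAS method converges at a rate of $k^{-1}$ with a coarse space of dimension $k^{d-2+2\alpha}H^{-2}$ (Theorem~\ref{thm:gmres}).
\end{itemize}
Since the background is arbitrary, the last statement holds for almost every coefficient in the sense of prevalence (Corollary~\ref{cor:prevalent}). The random field contains layered components. In two dimensions we also treat a field without them, and obtain a weaker exponent that is still below $d-1$.

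The mechanism is well known in mesoscopic physics. A disordered conductor with $N$ channels, length $L$ and mean free path $\ell$ has about $N\ell/L$ open channels, and the others are exponentially closed \cite{Dorokhov,MPK,Beenakker}. These predictions come from random-matrix models. For lattice operators with independent site potentials there are recent preprints on localization in two dimensions \cite{OpenAI} and on diffusion at weak disorder in three \cite{QD}; we do not use them. We are not aware of an earlier proof that roughness lowers the rank of a Helmholtz Green's operator below $k^{d-1}$.

The proof reveals the medium layer by layer, so that the reflection operator becomes a martingale. Reciprocity forces each increment of this martingale to be large as long as much energy reaches the current layer. To see this, we move one random coefficient into the complex plane, where it becomes an absorber that hides the unrevealed part of the medium. Trading an average for absorption goes back to Lloyd \cite{Lloyd}. We also use exponential decay in the manner of Combes and Thomas \cite{CT}, spectral averaging \cite{CH}, and a weak-type bound for dissipative operators of the kind developed by Naboko; see \cite{AENSS}. Extracting one collective variable from many independent ones is an idea found in \cite{Schenker}. The versions of these tools that we need are proved below.

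Section~\ref{sec:msgfem} introduces the media and MS-GFEM and states the approximation results. Section~\ref{sec:slab} proves the slab estimate. The preconditioner is analyzed in Section~\ref{sec:ras}, and Section~\ref{sec:conclusion} discusses what remains open.

\section{MS-GFEM for discretized Helmholtz problems in rough media}\label{sec:msgfem}

\subsection{Problem formulation and discretization}

Let $\Omega=(0,1)^d$ with $d\in\{2,3\}$. We consider
\[
-\operatorname{div}(A\nabla u)-k^2V^2u=f\ \text{ in }\Omega,\qquad A\nabla u\cdot\mathbf n-\ii k\beta u=g\ \text{ on }\partial\Omega .
\]
Here $A\in L^\infty(\Omega;\mathbb R^{d\times d}_{\rm sym})$ is uniformly elliptic and $0\le\beta\in L^\infty(\partial\Omega)$. Both are deterministic.

To describe $V^2$, fix $\alpha\in[0,\frac12)$ and set $a_j=2^{-\alpha j}(1+j)^{-2}$ and $\theta(t)=\max\{0,1-|t|\}$. Define
\begin{align*}
Z_0(x)&=\gamma_0+\sum_{j\ge0}a_j\sum_{\mathbf z\in\{0,\dots,2^j\}^d}\gamma_{j,\mathbf z}\prod_{i=1}^d\theta(2^jx_i-z_i),\\
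Z_i(x)&=\sum_{j\ge0}a_j\sum_{z=0}^{2^j}\gamma^{(i)}_{j,z}\,\theta(2^jx_i-z),\qquad i=1,\dots,d,
\end{align*}
where all the coefficients $\gamma$ are independent with density $\mathsf p(t)=\frac{15}{16}(1-t^2)^2$ on $[-1,1]$. The inner sums are bounded by $1$ and have Lipschitz constants $O(2^j)$. Hence the series converge absolutely in $C^\alpha(\overline\Omega)$, uniformly in the coefficients. The field $Z_0$ has no elongated features, while $Z_i$ is a layering in the direction $x_i$.

\begin{assumption}\label{ass:medium}
Let $q_0\in L^\infty(\Omega;\mathbb R)$ be deterministic and $\sigma>0$. One of the following holds.
\begin{itemize}
\item[(L)] $V^2=q_0+\sigma(Z_0+Z_1+\dots+Z_d)$. In this case we set $\mu=2\alpha$.
\item[(I)] $d=2$ and $V^2=q_0+\sigma Z_0$. In this case we set $\mu=(2+4\alpha)/(3+2\alpha)$.
\end{itemize}
\end{assumption}

In both cases $2\alpha\le\mu<1$. The amplitude $\sigma$ may be arbitrarily small, and positivity of $V^2$ is never used.

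Let $U_h(\Omega)$ be the Lagrange finite element space of a fixed degree on a shape-regular simplicial mesh with $kh\le1$, and let $I_h$ be the nodal interpolation. We also allow $h=0$, meaning $U_h=H^1$ and $I_h=\mathrm{id}$. A \emph{box} is an axis-parallel box $D\subset\Omega$ that is a union of elements and has all sides at least $1/k$. We write $U_h(D)$ for the restricted space, and $U_{h,0}(D)$ for the subspace of functions vanishing on the artificial boundary $\partial D\cap\Omega$. Set
\begin{gather*}
\B_D(u,v)=\int_D\big(A\nabla u\cdot\nabla\bar v-k^2V^2u\bar v\big)-\ii k\int_{\partial D\cap\partial\Omega}\beta u\bar v,\qquad \B=\B_\Omega,\\
\|u\|_{1,D}^2=\|\nabla u\|_{L^2(D)}^2+k^2\|u\|^2_{L^2(D)} .
\end{gather*}
The dual norm of an antilinear functional $F$ is denoted by $\|F\|_*$. We say that $F$ is \emph{supported in} a set $E$ if $F(v)=0$ whenever $v$ vanishes on $E$. When it exists, $G_DF\in U_h(D)$ is the solution of $\B_D(u,v)=F(v)$ for all $v\in U_h(D)$.

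The constants $C$ and $c$ depend only on $d$, $\alpha$, $\sigma$, the bounds on $A$, $\beta$ and $q_0$, the polynomial degree, the shape regularity, and the constants in Assumption~\ref{ass:dd} below. All statements are for $k\ge k_0$, where $k_0$ has the same dependence. Throughout,
\[
\kappa\ge\log k\quad\text{is an integer.}
\]
It controls both the accuracy and the failure probability. We write $a\lessapprox b$ if $a\le\kappa^rb$ for an absolute constant $r$. Since $\kappa\ge\log k_0$, factors $C$ can be absorbed in this notation.

\subsection{MS-GFEM}

\begin{assumption}\label{ass:dd}
The boxes $\omega_i\subset\omega_i^*$, $i=1,\dots,M$, have the following properties. The sides of $\omega_i^*$ lie in $[cH,H]$, and $\operatorname{dist}(\omega_i,\partial\omega_i^*\cap\Omega)\ge cH$. Each point lies in at most $C$ of the $\omega_i^*$, so that $M\le CH^{-d}$. There are Lipschitz functions $0\le\chi_i\le1$ on $\overline\Omega$, supported in $\overline{\omega_i}$, with $\sum_i\chi_i=1$ and $|\nabla\chi_i|\le Ck$.
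\end{assumption}

Following \cite{MAS,MASZ}, we define the Helmholtz-harmonic spaces
\[
U_{h,\B}(\omega_i^*)=\{u\in U_h(\omega_i^*):\ \B_{\omega_i^*}(u,v)=0\ \ \forall v\in U_{h,0}(\omega_i^*)\}
\]
and the operators $P_iu=I_h(\chi_iu)$. Let $\lambda_{i,1}^{1/2}\ge\lambda_{i,2}^{1/2}\ge\cdots$ be the singular values of $P_i:U_{h,\B}(\omega_i^*)\to U_{h,0}(\omega_i^*)$, with the norm $\|\cdot\|_{1,\omega_i^*}$ on both spaces. Let $\phi_{i,j}$ be the right singular vectors. These are the eigenpairs of the MS-GFEM eigenproblem, and the coarse space is
\[
S_n=\operatorname{span}\{P_i\phi_{i,j}:\ 1\le i\le M,\ 1\le j\le n\}.
\]
If the local space has dimension less than $n$, all its basis functions are used.

\subsection{Convergence theory of MS-GFEM}

Our main result bounds the numerical rank of the Green's operator across a slab.

\begin{theorem}\label{thm:slab}
There is an absolute constant $r$ with the following property. Let Assumption~\ref{ass:medium} hold, let $D=I\times D'$ be a box, and let $(t,t+\delta)\subset I$ with $k\delta\ge\kappa^rk^{\mu/2}$. Then, with probability at least $1-e^{-\kappa}$, the operator $G_D$ exists and there are
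\begin{equation}\label{eq:rank}
n\le\kappa^r\Big(1+k^\mu\,\frac{k^{d-1}|D'|}{k\delta}\Big)
\end{equation}
continuous linear conditions on $F$ such that
\[
\|G_DF\|_{1,D\cap\{x_1<t\}}\le e^{-\kappa}\|F\|_*
\]
for every $F$ that is supported in $\{x_1\ge t+\delta\}$ and satisfies these conditions.
\end{theorem}

By symmetry, the same holds in each coordinate direction and for both orientations. The bound \eqref{eq:rank} has the form of Ohm's law, with a mean free path of $k^\mu$ wavelengths. We also need a stability estimate of Wegner type, which is analogous to the polynomial bounds at most frequencies in \cite{LSW}. Both results are proved in Section~\ref{sec:slab}.

\begin{lemma}\label{lem:stab}
Let $D$ be a box, let $U=U_h(D)$ or $U=U_{h,0}(D)$, and let $\Gamma>0$. With probability at least $1-Ck^6/\Gamma$, the problem $\B_D(u,v)=F(v)$, $v\in U$, has a unique solution $u\in U$ for each $F\in U^*$, and $\|u\|_{1,D}\le\Gamma\|F\|_*$.
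\end{lemma}

\begin{corollary}\label{cor:local}
There is an absolute constant $r$ with the following property. Let Assumptions~\ref{ass:medium} and \ref{ass:dd} hold, and let $kH\ge\kappa^rk^{\mu/2}$. Then, for each $i$, with probability at least $1-e^{-\kappa}$,
\[
\lambda_{i,n+1}^{1/2}\le e^{-\kappa}\qquad\text{for all }\ n\ge\kappa^r\,k^{\mu}(kH)^{d-2}.
\]
\end{corollary}

\begin{proof}
Let $D=\omega_i^*$ and $u\in U_{h,\B}(D)$. The functional $F=\B_D(u,\cdot)$ vanishes on $U_{h,0}(D)$, and $\|F\|_*\le C\|u\|_{1,D}$. For each of the at most $2d$ artificial faces $e$ of $D$, choose a function $\varphi_e$ supported within distance $1/k$ of $e$, with $0\le\varphi_e\le1$ and $|\nabla\varphi_e|\le Ck$, such that $\sum_e\varphi_e=1$ on the artificial boundary. Put $F_e(v)=F(I_h(\varphi_ev))$.

Then $F=\sum_eF_e$, the functional $F_e$ is supported within distance $1/k$ of $e$, and $\|F_e\|_*\le C\|u\|_{1,D}$ by \eqref{eq:interp} below. A slab of thickness $cH/2$ separates this support from $\omega_i$. Apply Theorem~\ref{thm:slab} to each of these slabs, with $2\kappa$ in place of $\kappa$. With probability at least $1-2de^{-2\kappa}$, we have $u=\sum_eG_DF_e$, and there are $\lessapprox k^\mu(kH)^{d-2}$ linear conditions on $u$ under which
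\[
\|P_iu\|_{1,D}\le C\|u\|_{1,\omega_i}\le Ce^{-2\kappa}\|u\|_{1,D}.
\]
The min-max principle gives the claim.
\end{proof}

\begin{remark}
A function $G_\Omega F$ is Helmholtz-harmonic away from the support of $F$. Hence Corollary~\ref{cor:local} also bounds the ranks of well-separated blocks of the inverse stiffness matrix. In case (L) with $d=2$ and $\alpha=0$ these ranks are polylogarithmic in $k$. Thus the high-frequency problem has the low-rank structure that is known for coercive problems \cite{BH} and that fails in free space \cite{EZ}.
\end{remark}

\section{Transmission through a random slab}\label{sec:slab}

In this section we rescale by $x\mapsto kx$. The wavenumber is then $1$, the mesh size is at most $1$, the sides of $D$ lie in $[1,k]$, and $\|\cdot\|_1$ is the usual $H^1$-norm. We write $D(a,b)=D\cap\{a<x_1<b\}$ and denote by $N\ge1$ the measure of the cross-section of $D$.

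For a complex function $q\in L^\infty(D)$, let $\B_q$ be the rescaled form $\B_D$ with $q$ in place of $V^2$, and let $G_q$ be its solution operator. Unless indicated otherwise, operators act on $L^2(D)$ and $\|\cdot\|$ is the $L^2$-norm or the associated operator norm. We write $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm, $\|\cdot\|_{S_p}$ for the Schatten norms, and $\nu(X;s)$ for the number of singular values of $X$ larger than $s$.

\subsection{Deterministic estimates}

Let $\im q\ge\varepsilon$ with $0<\varepsilon\le1$. The imaginary part of $\B_q(u,u)=F(u)$ gives
\begin{equation}\label{eq:energy}
\int_D\im q\,|u|^2\le-\im F(u),\qquad u=G_qF .
\end{equation}
For $F\in L^2(D)$ the right-hand side equals $\im(G_qF,F)$. Together with the real part and the Lax--Milgram lemma, this shows that $G_q$ exists. If $|q|\le C$, then
\begin{equation}\label{eq:apriori}
\|G_q\|_{*\to1}\le C/\varepsilon,\qquad \|G_q\|_{\HS}\le\|G_q\|_{S_{7/4}}\le Ck^3/\varepsilon .
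\end{equation}
The second bound holds because the embedding $H^1(D)\to L^2(D)$ lies in $S_{7/2}$. Indeed, the Neumann eigenvalues $\varkappa_j$ of the box satisfy $\sum_j(1+\varkappa_j)^{-7/4}\le C|D|$ for $d\le3$. We will also use the resolvent identity and reciprocity,
\begin{equation}\label{eq:resolvent}
G_{q'}-G_q=G_{q'}(q'-q)G_q=G_q(q'-q)G_{q'},\qquad \int_D(G_qf)\,g=\int_Df\,(G_qg).
\end{equation}

Let $\chi$ be real and Lipschitz, $v\in U_h(D)$, and $e=\chi v-I_h(\chi v)$. On an element $K$, the function $e$ does not change if a constant is subtracted from $\chi$. Scaling therefore gives
\begin{equation}\label{eq:interp}
\|e\|_{L^2(K)}+h_K\|\nabla e\|_{L^2(K)}+h_K^{1/2}\|e\|_{L^2(\partial K)}\le Ch_K\|\nabla\chi\|_{L^\infty(K)}\|v\|_{L^2(K)} .
\end{equation}
With the inverse trace inequality we obtain, for $u\in U_h(D)$ and $|q|\le C$,
\begin{equation}\label{eq:comm}
|\B_q(u,e)|\le C\sum_K\|\nabla\chi\|_{L^\infty(K)}\|u\|_{1,K}\|v\|_{L^2(K)} .
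\end{equation}
For $h=0$ we have $e=0$.

\begin{lemma}\label{lem:decay}
Let $|q|\le C$, $\im q\ge\varepsilon$, and $u=G_qF$.
\begin{itemize}
\item[(i)] If $F$ is supported outside $D(a-3,b+3)$, then $\|u\|_{1,D(a,b)}\le C\|u\|_{L^2(D(a-3,b+3))}$.
\item[(ii)] Let $0<\eta\le1$, $w\ge3$, and $\im q\ge\eta/2$ on $D(t-w,t+w)$. If $F$ is supported in $\{x_1\le t-w\}$, then $\|u\|_{1,D(t+w,\infty)}\le C\varepsilon^{-1}e^{-c\eta w}\|F\|_*$. The same holds with the two sides exchanged.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\chi(x_1)$ be $1$ on $[a,b]$ and $0$ outside $[a-1,b+1]$, with $|\chi'|\le1$. Test the equation with $I_h(\chi^2u)$ and take the real part. We have $\|\nabla\chi^2\|_{L^\infty(K)}\le2(\min_K\chi+h_K)$. By the inverse inequality, the error \eqref{eq:comm} is thus at most $C\sum_K(\|\chi\nabla u\|_{L^2(K)}+\|u\|_{L^2(K)})\|u\|_{L^2(K)}$, summed over the elements that meet $\operatorname{supp}\chi$. Young's inequality gives the claim.

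(ii) Set $W(s)=\int_{D(s,\infty)}\im q\,|u|^2$. Suppose that $[s,s+l+8]\subset[t-w,t+w]$, and let $\chi(x_1)$ rise linearly from $0$ to $1$ on $[s+4,s+l+4]$. Test with $I_h(\chi u)$ and take the imaginary part. By \eqref{eq:comm} and (i),
\[
W(s+l+4)\le\frac Cl\|u\|^2_{1,D(s+3,s+l+5)}\le\frac Cl\|u\|^2_{L^2(D(s,s+l+8))}\le\frac{C}{l\eta}W(s).
\]
So $W$ is halved over each distance $C/\eta$ inside the absorbing region. Since $W\le C\varepsilon^{-1}\|F\|_*^2$, we get $\varepsilon\|u\|^2_{L^2(D(t+w-3,\infty))}\le C\varepsilon^{-1}e^{-c\eta w}\|F\|_*^2$. Now apply (i).
\end{proof}

\subsection{Spectral averaging}

\begin{lemma}\label{lem:avg}
Let $\im q\ge\varepsilon$, $0\le\psi\le1$, $\eta>0$, and $J=(\eta\psi)^{1/2}$. Write $G_\zeta=G_{q+\zeta\psi}$ and $d\mathsf P(\xi)=\eta\,d\xi/(\pi(\xi^2+\eta^2))$. For Hilbert--Schmidt operators $X,X_1,X_2$ and $s>0$,
\begin{align}
\int_{\mathbb R}\|(\im q)^{1/2}G_\xi JX\|_{\HS}^2\,d\mathsf P(\xi)&\le\|X\|_{\HS}^2,\label{eq:avg1}\\
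\int_{\mathbb R}\nu(X_1JG_\xi JX_2;s)\,d\mathsf P(\xi)&\le\frac6s\,\|X_1\|_{\HS}\|X_2\|_{\HS}.\label{eq:avg2}
\end{align}
\end{lemma}

\begin{proof}
The operator $JG_\zeta J$ is holomorphic near the closed upper half-plane. By \eqref{eq:energy}, its imaginary part is nonnegative there, and $\|JG_{\ii\eta}J\|\le1$. A nonnegative harmonic function $\mathsf h$ that is continuous up to the real axis satisfies $\int\mathsf h\,d\mathsf P\le\mathsf h(\ii\eta)$. Taking $\mathsf h(\zeta)=\im(JG_\zeta Jv,v)$, using \eqref{eq:energy}, and summing over the columns $v$ of $X$ gives \eqref{eq:avg1}.

For \eqref{eq:avg2} we may assume $\|X_1\|_{\HS}=\|X_2\|_{\HS}$. Let $X=(X_1^*,X_2):L^2\oplus L^2\to L^2$ and $Q(\zeta)=s^{-1}X^*JG_\zeta JX$. This operator is of trace class, $\im Q\ge0$, and $s^{-1}X_1JG_\zeta JX_2$ is one of its blocks. Since
\[
(1-\ii Q)^*(1-\ii Q)=1+2\im Q+Q^*Q\ge1+Q^*Q,
\]
the function $\mathsf h=\log|\det(1-\ii Q)|$ is harmonic and $\mathsf h\ge\frac12(\log2)\,\nu(Q;1)$. Finally, $\mathsf h(\ii\eta)\le\|Q(\ii\eta)\|_{S_1}\le2s^{-1}\|X_1\|_{\HS}\|X_2\|_{\HS}$.
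\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stab}]
The bounds \eqref{eq:energy} and \eqref{eq:apriori}, and Lemma~\ref{lem:avg}, hold on either space $U$. Write $V^2=q'+\xi$ with $\xi=\sigma\gamma_0$, and condition on $q'$. Apply Lemma~\ref{lem:avg} with $q=q'+\ii\varepsilon$ and $\psi=\eta=1$. With $z=\xi-\ii$,
\begin{equation}\label{eq:second}
G_\xi=G_\ii+zG_\ii^2+z^2G_\ii G_\xi G_\ii,\qquad \|G_\ii\|_{*\to1}\le C,\quad\|G_\ii\|_{\HS}\le Ck^3 .
\end{equation}
The law of $\xi$ is at most $C\mathsf P$. For $s\ge1$, \eqref{eq:avg2} therefore gives $\|G_\ii G_\xi G_\ii\|\le s$ outside an event of probability $Ck^6/s$. Using \eqref{eq:second} twice, we get first $\|G_\xi\|\le Cs$ and then $\|G_\xi\|_{*\to1}\le C_1s$, with $C_1\ge1$ independent of $\varepsilon$. Choose $\varepsilon=1/(2C_1s)$ and remove the absorption by a Neumann series. This proves the lemma for $\Gamma=2C_1s$. For smaller $\Gamma$ it is vacuous.
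\end{proof}

\subsection{Random walls}\label{sec:walls}

We now describe the structure that will be extracted from the medium in Section~\ref{sec:extract}. Fix
\[
\varepsilon=e^{-50\kappa},\qquad \kappa^3\le w\le k,\qquad \eta=\kappa^2/w .
\]
A \emph{wall} with center $t_\ell\in w\mathbb Z$ is the piecewise linear function $\psi_\ell(x_1)$ that equals $2^{-|j|}$ at $t_\ell+jw$ for $|j|\le\kappa^2$, and $0$ at the other points of $w\mathbb Z$. With $e_\ell=2^{-|x_1-t_\ell|/w}$ we have
\begin{equation}\label{eq:ramp}
\psi_\ell\le2e_\ell,\qquad e_\ell\le\psi_\ell+2^{-\kappa^2}.
\end{equation}
We consider walls whose supports lie in $D$ and are at least $2w$ apart, numbered from left to right.

Let $\rho_0\le1$ be a small constant, fixed in the proof of Proposition~\ref{prop:ohm}. Let $\rho\in(\rho_0/2,\rho_0]$ with $w/\rho\in\mathbb N$, and let $\theta_c$ be the multilinear hat function at the node $x_c\in\rho\mathbb Z^d$. Let $\mathcal C_\ell$ index the nodes for which $\vartheta_c:=\psi_\ell(x_c)\theta_c$ is not identically zero on $D$. Then
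\[
\sum_{c\in\mathcal C_\ell}\vartheta_c=\psi_\ell\ \text{ on }D,\qquad|\mathcal C_\ell|\lessapprox Nw .
\]
The random coefficient is
\begin{equation}\label{eq:ensemble}
q=q_*+\ii\varepsilon+\sum_\ell\Big(\xi_\ell\psi_\ell+\sum_{c\in\mathcal C_\ell}\tau_c\vartheta_c\Big).
\end{equation}
Here $q_*$ is real and deterministic with $|q_*|\le C$, and all the variables $\xi_\ell$, $\tau_c$ are independent. Each $\xi_\ell$ is uniform on $[-\kappa\eta,\kappa\eta]$, and
\begin{equation}\label{eq:cells}
\E\tau_c=0,\qquad|\tau_c|\le b:=c_1\eta,\qquad v_c:=\E\tau_c^2\ge c_0b^2,
\end{equation}
with an absolute constant $c_0\in(0,1]$ and $c_1=c_0/24$.

We \emph{close} the wall $\ell$ by replacing $\xi_\ell$ with $\ii\eta$; otherwise the wall is \emph{open}. Set $J_\ell=(\eta\psi_\ell)^{1/2}$. For any configuration with solution operator $G$, \eqref{eq:energy} gives
\begin{equation}\label{eq:contr}
\|J_jGJ_\ell\|\le1\qquad\text{if the walls $j$ and $\ell$ are closed.}
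\end{equation}

A quantity is called \emph{negligible}, written $\negl$, if its norm is deterministically $O(e^{-c\kappa^2})$. It stays negligible after multiplication by fixed powers of $k$, $\kappa$, $\eta^{-1}$ and $\varepsilon^{-1}$. By Lemma~\ref{lem:decay}(ii), the part of $G$ that maps sources on one side of a closed wall to the other side is negligible. On $L^2$ it is also negligible in the Hilbert--Schmidt norm, by \eqref{eq:apriori} and the inequality $\|X\|_{\HS}^2\le\|X\|^{1/4}\|X\|_{S_{7/4}}^{7/4}$.

Let $G$ belong to a configuration in which the wall $\ell$ is open, and let $G^\circ$ be obtained by closing it. Put $z_\ell=\xi_\ell/\eta-\ii$, so that $|z_\ell|\le2\kappa$. By \eqref{eq:resolvent},
\begin{equation}\label{eq:open}
\begin{gathered}
G=G^\circ+z_\ell GJ_\ell^2G^\circ=G^\circ+z_\ell G^\circ J_\ell Y_\ell J_\ell G^\circ,\\
Y_\ell:=1+z_\ell J_\ell GJ_\ell=(1-z_\ell J_\ell G^\circ J_\ell)^{-1},\qquad\|Y_\ell\|\le1+2\kappa/\varepsilon .
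\end{gathered}
\end{equation}
The law of $\xi_\ell$ is at most $\pi\kappa\,\mathsf P$. Let $X,X_1,X_2$ be independent of $\xi_\ell$, and let the wall $j$ be closed. Then Lemma~\ref{lem:avg} and $\|X_1X_2\|_{S_1}\le\|X_1\|_{\HS}\|X_2\|_{\HS}$ give
\begin{equation}\label{eq:wegner}
\E_{\xi_\ell}\|J_jGJ_\ell X\|_{\HS}^2\lessapprox\|X\|_{\HS}^2,\qquad
\E_{\xi_\ell}\,\nu(X_1Y_\ell X_2;s)\lessapprox s^{-1}\|X_1\|_{\HS}\|X_2\|_{\HS}.
\end{equation}

\subsection{Ohm's law}

The following proposition is the core of the paper.

\begin{proposition}\label{prop:ohm}
Consider consecutive walls $0,1,\dots,m+1$ with $m\ge\kappa^2$. Let the walls $0$ and $m+1$ be closed and the walls $1,\dots,m$ be open. All other walls may be open or closed. Then, with the expectation taken over the variables of the walls $1,\dots,m$ only,
\[
\E\|J_{m+1}GJ_0\|_{\HS}^2\lessapprox1+Nw/m .
\]
\end{proposition}

\begin{proof}
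Define the reflection and transmission operators $R=J_0GJ_0$ and $T=J_{m+1}GJ_0$. Let $\F_\ell$ be generated by the variables of the walls $1,\dots,\ell$, and set
\[
R_\ell=\E[R\mid\F_\ell],\qquad d_\ell=\E\|R-R_\ell\|_{\HS}^2+\E\|T\|_{\HS}^2 .
\]
Then $d_m=\E\|T\|_{\HS}^2$, $d_0\le e^{C\kappa}$, and $d_{\ell-1}-d_\ell=\E\|R_\ell-R_{\ell-1}\|_{\HS}^2$.

Fix $\ell\in\{1,\dots,m\}$ and write $\tau=(\tau_c)_{c\in\mathcal C_\ell}$. Let $G^\circ$ be obtained from $G$ by closing the wall $\ell$. Let $G^\tau$ be obtained from $G^\circ$ by setting all variables of the walls $\ell+1,\dots,m$ to zero. Define
\[
\Phi^\tau=G^\tau J_0,\qquad\Phi=\Phi^{\tau}|_{\tau=0},\qquad g=\|J_\ell\Phi\|_{\HS}^2 .
\]
The quantity $g$ is $\F_{\ell-1}$-measurable; it is the power that the closed wall $\ell$ absorbs. The later variables act behind a closed wall, so \eqref{eq:resolvent} gives
\begin{equation}\label{eq:shield}
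G^\circ J_0=\Phi^\tau+\negl,\qquad J_{m+1}G^\circ J_0=\negl
\end{equation}
in the Hilbert--Schmidt norm. Moreover, $|\sum_c\tau_c\vartheta_c|\le c_1J_\ell^2$. Hence, by \eqref{eq:resolvent} and \eqref{eq:contr},
\begin{equation}\label{eq:born}
\|J_\ell(\Phi^\tau-\Phi)\|_{\HS}\le c_1\|J_\ell\Phi\|_{\HS}.
\end{equation}

\emph{Step 1: $g$ controls the remaining variance.} By \eqref{eq:open} and \eqref{eq:shield},
\[
R-J_0\Phi^\tau=z_\ell J_0GJ_\ell\,(J_\ell\Phi^\tau)+\negl,\qquad T=z_\ell J_{m+1}GJ_\ell\,(J_\ell\Phi^\tau)+\negl .
\]
The operator $J_0\Phi^\tau$ is $\F_\ell$-measurable, and $R_\ell$ is the best $\F_\ell$-measurable approximation of $R$. Since $\Phi^\tau$ is independent of $\xi_\ell$, \eqref{eq:wegner} and \eqref{eq:born} yield
\begin{equation}\label{eq:upper}
d_\ell\lessapprox\E g+\negl .
\end{equation}

\emph{Step 2: a closed wall scatters back.} In this step we condition on $\F_{\ell-1}$. Choose a real orthonormal basis $(f_a)$ of $L^2(D)$ and consider the $\ell^2$-valued function $\phi=(\Phi f_a)_a$. By reciprocity, the operator $S_c=J_0G^\tau\vartheta_cG^\tau J_0|_{\tau=0}$ has the matrix $\int\vartheta_c\,\phi\otimes\phi$, with no complex conjugation. Let $\mathsf m_c$ be the $\vartheta_c$-weighted mean of $\phi$ on $D$. Then
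\[
\int\vartheta_c\,\phi\otimes\phi=\Big(\int\vartheta_c\Big)\mathsf m_c\otimes\mathsf m_c+\int\vartheta_c\,(\phi-\mathsf m_c)\otimes(\phi-\mathsf m_c),
\]
and $\|\mathsf m_c\otimes\mathsf m_c\|_{\HS}=|\mathsf m_c|^2$. Therefore
\[
\|S_c\|_{\HS}\ge\int\vartheta_c|\phi|^2-2\int\vartheta_c|\phi-\mathsf m_c|^2 .
\]
Apply Poincar\'e's inequality on the boxes $D\cap\operatorname{supp}\theta_c$, then Lemma~\ref{lem:decay}(i) on slabs of unit thickness, and then \eqref{eq:ramp}. This gives
\[
\sum_c\int\vartheta_c|\phi-\mathsf m_c|^2\le C\rho^2\int_{\operatorname{supp}\psi_\ell}e_\ell|\nabla\phi|^2\le C\rho^2\int e_\ell|\phi|^2\le C\rho^2\int\psi_\ell|\phi|^2+\negl,
\]
with $C$ independent of $\rho$. We fix $\rho_0$ so that $C\rho_0^2\le\frac18$. Since $\int\psi_\ell|\phi|^2=g/\eta$, we obtain
\begin{equation}\label{eq:main-term}
\sum_c\|S_c\|_{\HS}\ge\frac{3g}{4\eta}-\negl .
\end{equation}

Let $\tau^c$ be $\tau$ with $\tau_c$ replaced by an independent copy $\tau_c'$. Symmetrization and \eqref{eq:resolvent} give
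\[
\E_\tau[\tau_cJ_0\Phi^\tau]=\tfrac12\E\big[(\tau_c-\tau_c')^2\,J_0G^{\tau^c}\vartheta_cG^\tau J_0\big].
\]
Set $\mathsf a_c=\|\vartheta_c^{1/2}\Phi\|_{\HS}$ and $\mathsf b_c^2=\E_\tau\|\vartheta_c^{1/2}(\Phi^\tau-\Phi)\|_{\HS}^2$. Recall that $\frac12\E(\tau_c-\tau_c')^2=v_c$ and that $\tau^c$ has the same law as $\tau$. By reciprocity and the Cauchy--Schwarz inequality,
\[
\big\|v_c^{-1}\E_\tau[\tau_cJ_0\Phi^\tau]-S_c\big\|_{\HS}\le\frac{2b^2}{v_c}\,(2\mathsf a_c\mathsf b_c+\mathsf b_c^2).
\]
We have $\sum_c\mathsf a_c^2=g/\eta$, and $\sum_c\mathsf b_c^2\le c_1^2g/\eta$ by \eqref{eq:born}. So these errors add up to at most $6c_1g/(c_0\eta)=g/(4\eta)$. Put $\hat\tau_c=\tau_c/\sqrt{v_c}$. From \eqref{eq:main-term} and $\sqrt{v_c}\ge c\eta$ we conclude that
\begin{equation}\label{eq:chaos}
\sum_c\big\|\E_\tau[\hat\tau_cJ_0\Phi^\tau]\big\|_{\HS}\ge cg-\negl .
\end{equation}

\emph{Step 3: return to real coefficients.} Let $R(\zeta)$ denote $R$ with $\xi_\ell$ replaced by $\zeta$, and define
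\[
\Psi(\zeta)=\big(\E[\hat\tau_cR(\zeta)\mid\F_{\ell-1}]\big)_{c\in\mathcal C_\ell}.
\]
We regard $\Psi(\zeta)$ as an element of the Hilbert space with norm $\|\Psi\|^2=\E\sum_c\|\Psi_c\|_{\HS}^2$. The function $\Psi$ is holomorphic near the closure of the half-disc $\{|\zeta|<\kappa\eta,\ \im\zeta>0\}$, and $\|\Psi\|\le e^{C\kappa}$ there by \eqref{eq:apriori}. The variables $\hat\tau_c$ are orthonormal, centered, and independent of $\F_{\ell-1}$ and $\xi_\ell$. Bessel's inequality thus gives
\begin{equation}\label{eq:bessel}
\E_{\xi_\ell}\|\Psi(\xi_\ell)\|^2\le d_{\ell-1}-d_\ell .
\end{equation}
Suppose that $\E g\ge1$. By \eqref{eq:shield}, \eqref{eq:chaos} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:complexpoint}
\|\Psi(\ii\eta)\|^2\ge c\,(\E g)^2/|\mathcal C_\ell|\ge e^{-C\kappa}.
\end{equation}

Seen from $\ii\eta$, the arc of the half-disc has harmonic measure $\varpi=\frac4\pi\arctan(1/\kappa)\le2/\kappa$. On the diameter, harmonic measure is at most $\mathsf P$, and hence at most $\kappa$ times the law of $\xi_\ell$. Since $\log\|\Psi\|$ is subharmonic, Jensen's inequality gives
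\[
\log\|\Psi(\ii\eta)\|^2\le(1-\varpi)\log\Big(\frac{\kappa}{1-\varpi}\,\E_{\xi_\ell}\|\Psi(\xi_\ell)\|^2\Big)+C\varpi\kappa .
\]
Because $\varpi\kappa\le2$ and $\|\Psi(\ii\eta)\|^2\ge e^{-C\kappa}$, this implies $\|\Psi(\ii\eta)\|^2\le C\kappa\,\E_{\xi_\ell}\|\Psi(\xi_\ell)\|^2$. With \eqref{eq:bessel} and \eqref{eq:complexpoint},
\begin{equation}\label{eq:lower}
(\E g)^2\lessapprox Nw\,(d_{\ell-1}-d_\ell)\qquad\text{if }\E g\ge1 .
\end{equation}

\emph{Step 4: the recursion.} By \eqref{eq:upper} and \eqref{eq:lower}, there are $B_0\lessapprox1$ and $B\lessapprox Nw$ such that
\[
d_{\ell-1}\ge d_\ell+d_\ell^2/B\qquad\text{whenever }d_\ell\ge B_0 .
\]
We may take $B_0\ge1$. Suppose that $d_m\ge B_0$. Going backwards from a value at least $y\ge B_0$, the sequence reaches $2y$ within $1+B/y$ steps. Since $d_0\le e^{C\kappa}$, there are at most $C\kappa$ such doublings, and so $m\le C\kappa+2B/d_m$. As $m\ge\kappa^2$, it follows that $d_m\le4B/m$.
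\end{proof}

\subsection{From the Hilbert--Schmidt bound to low rank}

Proposition~\ref{prop:ohm} does not yet give a small rank at high accuracy. Moreover, resonances between consecutive slabs can amplify weakly transmitted waves. The next result deals with both points.

\begin{proposition}\label{prop:rank}
Let $G=G_q$ with $q$ as in \eqref{eq:ensemble}. Suppose that a slab contains at least $9\kappa^4m$ walls, where $m\ge\kappa^2$, and set $n_0=1+Nw/m$. With probability at least $1-2^{-\kappa^2}$, there are $\lessapprox n_0$ continuous linear conditions with the following property. If $F$ is supported to the right of the slab, satisfies these conditions, and $\|F\|_*\le1$, then the $H^1$-norm of $GF$ to the left of the slab is negligible.
\end{proposition}

\begin{proof}
Form $\kappa^2$ disjoint groups, each consisting of $2\kappa^2(2m+2)+1$ consecutive walls. In each group, call every $(2m+2)$-th wall a \emph{gate}, starting with the first, and number the gates $0,\dots,2\kappa^2$. Two adjacent gates are separated by $m$ walls, a middle wall, and $m$ further walls.

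Fix a group. Let $G^\circ$ be the solution operator obtained by closing all its gates and setting all variables of the walls outside the group to zero. For gates $j$ and $l$, put $g_{jl}=J_jG^\circ J_l$. These operators do not depend on the amplitudes $\xi_j$ of the gates. They satisfy $\|g_{jl}\|\le1$, and they are negligible for $|j-l|\ge2$.

\emph{Step 1: a trace-norm bound.} Let $|j-l|=1$. Denote the middle wall by $\star$, and indicate by a prime that it has been closed too. By \eqref{eq:open},
\[
g_{jl}=g_{jl}'+z_\star\,g'_{j\star}Y_\star\,g'_{\star l},\qquad\|g_{jl}'\|\le\varepsilon_1/2,
\]
where $\varepsilon_1=e^{-c\kappa^2}$. Proposition~\ref{prop:ohm} and reciprocity give $\E\|g'_{j\star}\|_{\HS}^2+\E\|g'_{\star l}\|_{\HS}^2\lessapprox n_0$. Hence, by \eqref{eq:wegner},
\[
\E\,\nu(g_{jl};s)\lessapprox n_0/s\qquad\text{for }s\ge\varepsilon_1 .
\]
The sum of the singular values of $g_{jl}$ above $\varepsilon_1$ equals $\varepsilon_1\nu(g_{jl};\varepsilon_1)+\int_{\varepsilon_1}^1\nu(g_{jl};s)\,ds$, so its expectation is $\lessapprox n_0$. Truncating the singular value decomposition and taking square roots, we obtain
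\begin{equation}\label{eq:factor}
g_{jl}=X_{jl}X'_{jl}+\negl,\qquad\E\|X_{jl}\|_{\HS}^2=\E\|X'_{jl}\|_{\HS}^2\lessapprox n_0 .
\end{equation}
The factors have norm at most $1$ and do not depend on the amplitudes of the gates.

\emph{Step 2: a good group.} For $0<j<2\kappa^2$ and $i,l\in\{j-1,j+1\}$, set
\[
Y_j=(1-z_jg_{jj})^{-1},\qquad T_{ijl}=X'_{ij}Y_jX_{jl}.
\]
By \eqref{eq:wegner} and \eqref{eq:factor}, the random integer $n=\sum_{i,j,l}\nu(T_{ijl};1/(8\kappa))$ has expectation at most $\kappa^rn_0$ for an absolute $r$. Call the group \emph{good} if $n\le2\kappa^rn_0$. This event has probability at least $\frac12$ and depends only on the variables of the group. So, with probability at least $1-2^{-\kappa^2}$, some group is good. We fix such a group.

\emph{Step 3: decay along the gates.} Let $u=GF$ and $y_j=J_ju$. By \eqref{eq:resolvent},
\[
u=G^\circ\hat F+\sum_jz_jG^\circ J_jy_j ,
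\]
where $\hat F$ consists of $F$ and the terms of $qu$ that come from the walls outside the group. Thus $\|\hat F\|_*\le C/\varepsilon$, and $\hat F$ is a sum of functionals supported to the left of the first gate and to the right of the last one. For $0<j<2\kappa^2$ we apply $J_j$, solve for $y_j$, and use \eqref{eq:factor}. With $v_{jl}=X'_{jl}y_l$ this gives
\begin{equation}\label{eq:chain}
y_j=Y_j\sum_{l=j\pm1}z_lX_{jl}v_{jl}+\negl,\qquad v_{ij}=\sum_{l=j\pm1}z_lT_{ijl}v_{jl}+\negl .
\end{equation}

We require each $v_{jl}$ to be orthogonal to the right singular vectors of the operators $T_{ijl}$ with singular values above $1/(8\kappa)$. These are $n$ continuous linear conditions on $F$. Under them, the numbers $\mathsf v_j=\max_i\|v_{ij}\|$ satisfy
\[
\mathsf v_j\le\tfrac12\max\{\mathsf v_{j-1},\mathsf v_{j+1}\}+\negl\quad(0<j<2\kappa^2),\qquad\max_j\mathsf v_j\le C/\varepsilon .
\]
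Iterating $\kappa^2-1$ times shows that $\mathsf v_{j\pm1}$ are negligible for the central gate $j=\kappa^2$. By \eqref{eq:chain}, so is $y_j$.

Finally, let $G^\bullet$ be obtained from $G$ by closing this gate only. Then $u=G^\bullet F+z_jG^\bullet J_jy_j$. The second term is negligible in $H^1(D)$. The first is negligible to the left of the slab by Lemma~\ref{lem:decay}(ii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:slab}}\label{sec:extract}

It remains to find the structure \eqref{eq:ensemble} inside the medium.

\begin{lemma}\label{lem:extract}
Let $\boldsymbol\gamma$ be a finite vector of independent variables with density $\mathsf p$, and let $\mathbf v$ be a deterministic vector with Euclidean norm $|\mathbf v|\le\frac17$. Then $\boldsymbol\gamma$ has the same law as $\boldsymbol\gamma'+\iota\,\upsilon\,\mathbf v$, where $\iota\in\{0,1\}$, $\mathbb P(\iota=1)\ge\frac12$, and $\upsilon$ is uniform on $[-1,1]$ and independent of $(\boldsymbol\gamma',\iota)$.
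\end{lemma}

\begin{proof}
Let $\mathsf f$ be the joint density and $\mathsf f_{\mathbf v}=\min\{\mathsf f(\cdot+\mathbf v),\mathsf f(\cdot-\mathbf v)\}$. Since $\int(\mathsf p')^2/\mathsf p=10$, we have $\|\mathbf v\cdot\nabla\sqrt{\mathsf f}\|_{L^2}^2=\frac{10}4|\mathbf v|^2$. Therefore
\[
1-\int\mathsf f_{\mathbf v}\le\big\|\sqrt{\mathsf f}(\cdot+\mathbf v)-\sqrt{\mathsf f}(\cdot-\mathbf v)\big\|_{L^2}\le\sqrt{10}\,|\mathbf v|\le\tfrac12 .
\]
As $\mathsf f$ is log-concave, $\mathsf f_{\mathbf v}(\cdot-s\mathbf v)\le\mathsf f$ for $|s|\le1$. Hence $\mathsf f$ is the sum of $\frac12\int_{-1}^1\mathsf f_{\mathbf v}(\cdot-s\mathbf v)\,ds$ and a nonnegative remainder. These two parts correspond to $\iota=1$ and $\iota=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slab}]
Let $L=k\delta$. Choose the levels $j$ and $j'$ such that
\[
w=k2^{-j}\in[\kappa^6k^{\mu/2},2\kappa^6k^{\mu/2}),\qquad\rho=k2^{-j'}\in(\rho_0/2,\rho_0].
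\]
Then $0\le j<j'\le C\kappa$, $a_j\ge c\kappa^{-2}(w/k)^\alpha$, and $a_{j'}\ge c\kappa^{-2}k^{-\alpha}$. The slab contains $m_0\ge cL/(\kappa^2w)$ walls with the spacing required in Section~\ref{sec:walls}.

\emph{The variables $\xi_\ell$.} The function $\psi_\ell$ is a combination of level-$j$ hat functions. We take these from $Z_1$ in case (L) and from $Z_0$ in case (I). Adding $\kappa\eta\psi_\ell$ to $V^2$ amounts to shifting their coefficients by a vector $\mathbf v_\ell$, whose entries are the nodal values of $\kappa\eta\psi_\ell/(\sigma a_j)$. The squared nodal values of $\psi_\ell$ sum to at most $C$ in case (L), and to at most $Ck/w$ in case (I). Thus
\[
|\mathbf v_\ell|^2\le C\kappa^{10}\frac{k^{2\alpha}}{w^{2+2\alpha}}\quad\text{in case (L)},\qquad
|\mathbf v_\ell|^2\le C\kappa^{10}\frac{k^{1+2\alpha}}{w^{3+2\alpha}}\quad\text{in case (I)}.
\]
By the definition of $\mu$, both bounds are at most $C\kappa^{-2}$.

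Different walls involve disjoint sets of coefficients. So we can apply Lemma~\ref{lem:extract} to each wall independently and put $\xi_\ell=\kappa\eta\,\upsilon_\ell$. By Hoeffding's inequality, at least $m_0/4$ walls have $\iota_\ell=1$, with probability at least $1-e^{-m_0/8}$. We keep only these walls.

\emph{The variables $\tau_c$.} For $c\in\mathcal C_\ell$, the level-$j'$ part of $\sigma Z_0$ contains the term $\big(\sigma a_{j'}\gamma_c/\psi_\ell(x_c)\big)\vartheta_c$. The coefficient in parentheses ranges over an interval of length at least $2\sigma a_{j'}$. This exceeds $b$, because $b\le\kappa^{-4}k^{-\alpha}$. Divide the interval into equal pieces of length between $b/2$ and $b$, and condition on the piece that contains the coefficient. Let $\tau_c$ be the deviation of the coefficient from its conditional mean. Since $\mathsf p$ is a polynomial on $[-1,1]$, the conditional density is at most an absolute constant times $1/b$. This gives \eqref{eq:cells} with an absolute $c_0$.

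\emph{Conclusion.} Condition also on the pairs $(\boldsymbol\gamma_\ell',\iota_\ell)$ and on all unused coefficients. Then $q=V^2+\ii\varepsilon$ has the form \eqref{eq:ensemble}. If $r$ is large enough, $m=\lfloor m_0/(36\kappa^4)\rfloor$ is at least $\kappa^2$, and
\[
Nw/m\lessapprox Nw^2/L\lessapprox k^\mu N/L .
\]
Proposition~\ref{prop:rank} now gives the assertion for $G_{V^2+\ii\varepsilon}$, with negligible error and with failure probability at most $2^{-\kappa^2}+e^{-m_0/8}$.

By Lemma~\ref{lem:stab}, the operator $G_D$ exists and $\|G_D\|_{*\to1}\le e^{10\kappa}$, outside an event of probability $Ce^{-4\kappa}$. In that case a Neumann series gives $\|G_D-G_{V^2+\ii\varepsilon}\|_{*\to1}\le2e^{-30\kappa}$. Adding the errors and the failure probabilities completes the proof.
\end{proof}

\begin{remark}
For slabs orthogonal to $x_1$, the proof uses only $Z_0$ and $Z_1$. A medium with lateral heterogeneity that is layered in depth only therefore satisfies \eqref{eq:rank} with $\mu=2\alpha$ for horizontal slabs.
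\end{remark}

\section{MS-GFEM based two-level RAS method}\label{sec:ras}

\subsection{Two-level RAS preconditioner}

We use the hybrid preconditioner of \cite{MASZ} in its variant with local Dirichlet problems, with one change. The Galerkin coarse problem is only known there to be stable for $H\lesssim k^{-1}$, so we replace it by a minimal-residual problem.

For $v\in U_h(\Omega)$, define $\pi_iv\in U_{h,0}(\omega_i^*)$ by
\[
\B(\pi_iv,\varphi)=\B(v,\varphi)\qquad\forall\varphi\in U_{h,0}(\omega_i^*).
\]
Residuals are measured in the locally computable Hilbert norm
\[
\|F\|_\sharp^2=\sum_i\big\|F|_{U_{h,0}(\omega_i^*)}\big\|_*^2 .
\]
The bounded overlap, the identity $v=\sum_iP_iv$ and \eqref{eq:interp} show that $c\|F\|_*\le\|F\|_\sharp\le C\|F\|_*$. Let $\pi_Sv$ minimize $\|\B(v-\varphi,\cdot)\|_\sharp$ over $\varphi\in S_n$, and set
\begin{equation}\label{eq:map}
\mathcal Gv=\sum_iP_i\pi_iv+\pi_S\Big(v-\sum_iP_i\pi_iv\Big).
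\end{equation}

The map $\mathcal G$ depends on $v$ only through $\B(v,\cdot)$, so it is a preconditioned operator. To write it in matrix form, let $\mathbf B$ be the stiffness matrix and $\mathbf M_1^{-1}$ the one-level RAS preconditioner. Let $\mathbf W$ be the Gram matrix of $\|\cdot\|_\sharp$, which is a sum of local inverses, and let the columns of $\mathbf E_0$ be a basis of $S_n$. Then $\mathcal G$ has the matrix $\mathbf M^{-1}\mathbf B$, where
\[
\mathbf M^{-1}=\mathbf M_1^{-1}+\mathbf E_0\big(\mathbf E_0^*\mathbf B^*\mathbf W\mathbf B\mathbf E_0\big)^{-1}\mathbf E_0^*\mathbf B^*\mathbf W\big(\mathbf I-\mathbf B\mathbf M_1^{-1}\big).
\]
The coarse matrix is Hermitian, positive definite when $\mathbf B$ is invertible, and assembled from local solves.

\subsection{Convergence of preconditioned GMRES}

\begin{theorem}\label{thm:gmres}
There is an absolute constant $r$ with the following property. Let Assumptions~\ref{ass:medium} and \ref{ass:dd} hold, let $kH\ge\kappa^rk^{\mu/2}$, and take $n=\lceil\kappa^rk^\mu(kH)^{d-2}\rceil$. Then
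\[
\dim S_n\le C\kappa^r\,k^{d-2+\mu}H^{-2}.
\]
With probability at least $1-e^{-\kappa}$, the global, local and coarse problems are uniquely solvable, and
\begin{equation}\label{eq:contraction}
\|v-\mathcal Gv\|_{1,\Omega}\le e^{-\kappa}\|v\|_{1,\Omega}\qquad\forall v\in U_h(\Omega).
\end{equation}
On this event, for every right-hand side and initial guess, the Richardson iteration reduces the error by a factor $e^{-\kappa}$ in each step. The residuals $\mathbf r_j$ of preconditioned GMRES in the norm $\|\cdot\|_{1,\Omega}$ satisfy $\|\mathbf r_j\|_{1,\Omega}\le e^{-j\kappa}\|\mathbf r_0\|_{1,\Omega}$.
\end{theorem}

\begin{proof}
The bound on the dimension follows from $M\le CH^{-d}$. Let $\Gamma=e^{12\kappa}$, and consider the event on which
\begin{equation}\label{eq:event}
\text{the global and local solution operators have norm}\le\Gamma,\qquad\max_i\lambda_{i,n+1}^{1/2}\le e^{-26\kappa}.
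\end{equation}
Apply Lemma~\ref{lem:stab}, and Corollary~\ref{cor:local} with $26\kappa$ in place of $\kappa$. Since $M\le Ck^3$, this event has probability at least $1-Ce^{-3\kappa}$.

Assume \eqref{eq:event}, and let $v\in U_h(\Omega)$. The functions $v_i=v|_{\omega_i^*}-\pi_iv$ belong to $U_{h,\B}(\omega_i^*)$, and $\|v_i\|_{1,\omega_i^*}\le C\Gamma\|v\|_{1,\omega_i^*}$. Put $e=v-\sum_iP_i\pi_iv=\sum_iP_iv_i$. The singular value decompositions of the $P_i$ and the bounded overlap give
\[
\inf_{\varphi\in S_n}\|e-\varphi\|_{1,\Omega}\le Ce^{-26\kappa}\Big(\sum_i\|v_i\|_{1,\omega_i^*}^2\Big)^{1/2}\le C\Gamma e^{-26\kappa}\|v\|_{1,\Omega}.
\]
By global stability and the minimization property of $\pi_S$,
\[
\|v-\mathcal Gv\|_{1,\Omega}=\|e-\pi_Se\|_{1,\Omega}\le C\Gamma\inf_{\varphi\in S_n}\|\B(e-\varphi,\cdot)\|_\sharp\le C\Gamma^2e^{-26\kappa}\|v\|_{1,\Omega}.
\]
This proves \eqref{eq:contraction}. The Richardson error is propagated by $I-\mathcal G$. As in \cite{MASZ}, the minimal residual property of GMRES gives $\|\mathbf r_j\|_{1,\Omega}\le\|(I-\mathcal G)^j\mathbf r_0\|_{1,\Omega}$.
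\end{proof}

Taking $\kappa=\lceil s\log k\rceil$ with $s\ge1$ gives the rate $k^{-s}$ with probability at least $1-k^{-s}$.

Because the background $q_0$ is arbitrary, the result can be stated without reference to a random model. Recall from \cite{HSY} that a Borel subset of a Banach space is \emph{prevalent} if some compactly supported probability measure gives full measure to all of its translates. In finite dimensions this means that its complement is a Lebesgue null set.

\begin{corollary}\label{cor:prevalent}
Let $\mathcal X=C^\alpha(\overline\Omega)$ with $0<\alpha<\frac12$, or let $\alpha=0$ and $\mathcal X=C(\overline\Omega)$ or $L^\infty(\Omega)$. Fix $A$, $\beta$, $H$ and wavenumbers $k_j\ge j$. For each $j$, fix a mesh with $k_jh\le1$ and a decomposition as in Assumption~\ref{ass:dd}, with uniform constants. Then there is a prevalent set of coefficients $V^2\in\mathcal X$ for which the following holds for all sufficiently large $j$. The method \eqref{eq:map} converges at a rate of $k_j^{-2}$ with a coarse space of dimension at most
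\[
k_j^{\,d-2+2\alpha}(\log k_j)^{r},
\]
where $r$ is an absolute constant.
\end{corollary}

\begin{proof}
Take $\mu=2\alpha$ and $\kappa=\lceil2\log k_j\rceil$. Let $\mathcal S$ be the set of $V^2\in\mathcal X$ for which \eqref{eq:event} holds for all large $j$. The solution operators and the eigenvalues depend continuously on $V^2$ on the open set where the problems are well posed, so $\mathcal S$ is Borel. The proof of Theorem~\ref{thm:gmres} gives the conclusion for each $V^2\in\mathcal S$.

The law of $Z=Z_0+\dots+Z_d$ has compact support in $\mathcal X$, since $Z$ is a continuous function on a product of compact intervals. For every $q_0\in\mathcal X$, the probability that \eqref{eq:event} fails for $q_0+Z$ at the wavenumber $k_j$ is at most $j^{-2}$ for large $j$. By the Borel--Cantelli lemma, $q_0+Z\in\mathcal S$ almost surely.
\end{proof}

\section{Conclusions}\label{sec:conclusion}

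We have shown that the growth $k^{d-1}$ of local Helmholtz solution spaces is not typical of rough media. For almost every medium of H\"older exponent $\alpha<\frac12$, backscattering closes all but $k^{d-2+2\alpha+o(1)}$ channels. The MS-GFEM eigenproblems find the remaining ones automatically. This yields a wavenumber-robust two-level method with fixed subdomains whose coarse space is smaller, by a power of $k$, than the local spaces needed in a homogeneous medium.

Several questions remain. First, the results are asymptotic. The power of $\log k$ is large, we have not tried to optimize it, and we have not tested at which frequencies the gain becomes visible. The theorems concern the coarse space and the iteration count, not the cost of the local solves. Second, the exponent $\mu=2\alpha$ agrees with the Born approximation of the mean free path, but we have not proved a matching lower bound for diffusive media. Third, we expect the layered components to be unnecessary. Without them we obtain only the weaker exponent of case (I) in two dimensions, and no gain in three. Finally, it would be useful to know whether the Galerkin coarse problem is stable in this setting with high probability.

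\end{document}
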